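\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Fix}{{\rm Fix}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\bigskip\noindent{\it #1}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newcommand{\qed}{\hfill q.e.d.}
\begin{document}

\title{{\bf Submanifolds with sections\\ in symmetric spaces of compact type}}
\author{Claude}
\date{Autonomous unpublished manuscript}
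\maketitle

\begin{abstract}
We classify locally the submanifolds of codimension at least two with flat sections in an irreducible symmetric space of compact type. An open dense part of such a submanifold is foliated by pieces of principal orbits of Hermann actions. If the normal connection is flat, a single Hermann action preserves the submanifold. No completeness and no condition on focal radii or mean curvature is assumed. We also show that in rank at least two every non-trivial polar foliation of an open set has flat sections, and we prove a Berger type theorem for arbitrary submanifolds. As an application, the mean curvature flow of a compact submanifold of codimension at least two with flat sections and flat normal connection is reduced to a flow in a flat section.
\end{abstract}

\section{Introduction}
A submanifold $M$ of a symmetric space $N=G/K$ of compact type has {\it flat sections} if every normal space $\nu_xM$ is tangent to a flat totally geodesic submanifold. Following Terng-Thorbergsson [TT], a compact submanifold $M$ is called {\it equifocal} if

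\medskip
(E1) $M$ has flat sections,

(E2) the normal holonomy of $M$ is trivial,

(E3) the focal radii of $M$ are constant along each parallel normal field.

\medskip\noindent
The standard examples are the principal orbits of {\it Hermann actions}, that is, of the actions on $N$ of symmetric subgroups of $G$. Koike [Koi1,\,Koi2] reduced the mean curvature flow of an equifocal submanifold to an ordinary differential equation in a section and showed that it collapses unless the submanifold is minimal (see also Liu-Radeschi [LR]). His analysis of the singularity and his explicit description of the flow rest on the following fact, which combines the homogeneity theorem of Christ with the classification of Kollross.

\head{Fact 1 ([Ch], [HPTT], [Kol]).} {\sl An equifocal submanifold of codimension at least two in a simply connected irreducible symmetric space of compact type is a principal orbit of a Hermann action.}

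\bigskip
A Riemannian foliation is {\it polar} if its normal distribution is integrable. The integral manifolds of this distribution are totally geodesic, and they are called the sections. The next fact is due to Kollross-Lytchak for group actions and to Lytchak in codimension at least three. Codimension two is the subject of a recent preprint of Wiesendorf.

\head{Fact 2 ([KL], [L], [Wie]).} {\sl A non-trivial singular polar foliation of a simply connected irreducible symmetric space of compact type and of rank at least two has flat sections.}

\bigskip
Both facts are global. Christ's proof lifts $M$ to a Hilbert space, where (E3) makes the lift isoparametric, and then applies the theorem of Heintze-Liu [HL]. One would like to know which hypotheses really produce the symmetry. In a Euclidean space, (E1) is empty and (E2) leaves arbitrary functions free, so the rigidity comes from (E3). In symmetric spaces, Koike [Koi3] derived the constancy of the principal curvatures from (E1) and (E2) for complete curvature-adapted submanifolds whose codimension is the rank of $N$, under a further condition.

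We show that the symmetry comes from (E1) alone, and that it is a local phenomenon. Submanifolds are smooth, connected and immersed, and they need not be complete. We say that $M$ is {\it locally invariant} under a subgroup $H$ of $G$ if the Killing fields of $H$ are tangent to $M$. By a principal orbit we mean an orbit of maximal dimension.

\head{Theorem A.} {\sl Let $N$ be an irreducible symmetric space of compact type and $M$ be a submanifold of $N$ of codimension at least two with flat sections. Then the following statements hold:

{\rm(i)} An open dense subset of $M$ is foliated by open parts of principal orbits of Hermann actions.

{\rm(ii)} If the normal connection of $M$ is flat, then $M$ is locally invariant under a unique Hermann action $H\curvearrowright N$. The points of $M$ on principal orbits are dense in $M$. Near each of them, $M$ is an open part of $H\cdot M_0$, where $M_0$ is a submanifold with flat normal connection in a section of the action.

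{\rm(iii)} If ${\rm codim}\,M={\rm rank}\,N$, or if $M$ satisfies {\rm(E2)} and {\rm(E3)} locally, then $M$ is an open part of a principal orbit of a Hermann action.}

\bigskip
The converses of (i) and (ii) are elementary (see 2.2), so these statements are classifications. In (i) the action may vary from leaf to leaf, since any submanifold swept out by principal Hermann orbits has flat sections. Next we drop the assumption that the sections are flat.

\head{Theorem B.} {\sl Let $N$ be an irreducible symmetric space of compact type and of rank at least two. Let ${\cal F}$ be a polar foliation of a connected open subset of $N$ with $2\leq{\rm codim}\,{\cal F}<{\rm dim}\,N$. Then the following statements hold:

{\rm(i)} The sections of ${\cal F}$ are flat.

{\rm(ii)} All leaves of ${\cal F}$ are locally invariant under one Hermann action.}

\bigskip
Thus, near a principal orbit, ${\cal F}$ is the pull-back of a foliation of a Euclidean domain by parallel submanifolds with flat normal connection. Facts 1 and 2 are special cases of Theorems A and B. Our proofs use neither of them. They are finite dimensional and involve no classification.

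The last theorem concerns arbitrary submanifolds, among them the focal submanifolds of equifocal ones. Let $R$ be the curvature tensor of $N$ and $R^{\perp}$ be the normal curvature tensor of $M$. Consider, for all $y\in M$, the skew-symmetric endomorphisms
$$R^{\perp}(X,Y)\quad(X,Y\in T_yM),\qquad \zeta\mapsto(R(\xi,\eta)\zeta)^{\perp}\quad(\xi,\eta\in\nu_yM)\leqno(1.1)$$
of $\nu_yM$. Let $\Phi_x$ be the connected subgroup of $SO(\nu_xM)$ whose Lie algebra is generated by all their parallel translates to $x$. The idea of enlarging the normal holonomy group by the ambient curvature is due to Br\"uck [B].

\head{Theorem C.} {\sl Let $M$ be a submanifold of codimension at least two in an irreducible symmetric space $G/K$ of compact type. Then $\Phi_x$ acts transitively on the unit sphere of $\nu_xM$, or $M$ is locally invariant under a Hermann action of cohomogeneity at least two. In the second case, if $M$ is an orbit of a connected subgroup of $G$, then it is an orbit of this Hermann action.}

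\bigskip
This is a counterpart in symmetric spaces of the Berger type statement proposed by Olmos [O2] for homogeneous submanifolds of spheres. Here the alternative holds without homogeneity.

The hypotheses are needed. Every hypersurface has flat sections, and so does a product of hypersurfaces in a reducible space. Spheres have polar foliations with non-flat sections.

We describe the main idea. The centralizers of the normal spaces define a Gauss map of $M$ into a flag manifold of $G$. The second fundamental form of $M$ determines a totally real subspace $\Lambda$ of half dimension in the tangent space of this flag manifold. In codimension at least two, $\Lambda$ splits according to the directions of the roots, and the Maurer-Cartan equation shows that brackets between different directions stay in $\Lambda$. These brackets suffice to extend the conjugation in $\Lambda$ to an involution of the Lie algebra of $G$, much as in the Steinberg presentation of a Chevalley group. Thus the Hermann action is read off from the second fundamental form at a single point. In the last section, we apply Theorem A to the mean curvature flow.

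\section{Preliminaries}
Throughout the paper, $N=G/K$ is irreducible and of compact type. We refer to [He] for the standard facts on symmetric spaces.

\head{2.1. Killing fields.}
Let $\g$ be the Lie algebra of Killing fields of $N$, with the negative of the Killing form as its inner product. We scale the metric of $N$ accordingly. A subscript which is a subspace of $\g$ denotes the orthogonal projection to that subspace. The geodesic symmetry at $x\in N$ gives an involution $\theta_x$ and a decomposition $\g=\kk_x+\p_x$. We omit $x$ at the base point $o$. Either $\g$ is simple, or it is the sum of two simple ideals interchanged by $\theta$. In both cases $\p$ projects injectively to each simple ideal, and each simple ideal projects onto $\p$.

We identify $T_xN$ with $\p_x$. The value of $Z\in\g$ at $x$ is $Z_{\p_x}$. Hence $Z$ is tangent to a submanifold $M$ at $x$ if and only if $Z\perp\nu_xM$ in $\g$. Also, $M$ has flat sections if and only if every $\nu_xM$ is abelian. A vector field $\xi$ along $M$, regarded as a $\g$-valued function, satisfies
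$$d\xi(X)=\nabla_X\xi+[X,\xi].\leqno(2.1)$$
Brackets of vectors are always taken in $\g$, and we write $L_XY$ for the Lie bracket of vector fields on $M$. With $A$ the shape tensor, the Ricci equation is
$$\ip{R^{\perp}(X,Y)\xi}{\eta}=\ip{[A_{\xi},A_{\eta}]X}{Y}-\ip{[X,Y]}{[\xi,\eta]}.\leqno(2.2)$$

\head{2.2. Hermann actions.}
By a {\it Hermann involution} we mean an involutive automorphism $\sigma$ of $\g$ which is not the identity on any simple ideal. These involutions form a compact set. Let $\g=\h+\q$ be the decomposition into the $(\pm1)$-eigenspaces of $\sigma$, and let $H$ be the connected subgroup with Lie algebra $\h=\Fix\sigma$. The action of $H$ on $N$ is hyperpolar (see [HPTT]). The normal space of $H\cdot x$ at $x$ is $\q\cap\p_x$. If the orbit is principal, this space is abelian and is centralized by $\h\cap\kk_x$, its image $\Sigma$ under $\exp$ is a flat section, and equivariant normal fields of the orbit are parallel.

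Consequently, a submanifold has flat sections if a dense subset of it is a union of open parts of principal Hermann orbits. If $M=H\cdot M_0$ near a principal orbit, with $M_0\subset\Sigma$, then the parallel normal fields of $M_0$ in $\Sigma$ extend equivariantly to parallel normal fields of $M$, and those of $M$ restrict to parallel normal fields of $M_0$. So $M$ has flat normal connection if and only if $M_0$ does.

We shall use the following maximality property:
$$\begin{array}{l}\mbox{if a subalgebra $\h'$ contains $\h$ and $\h'_{\p_x}\neq\p_x$ for some $x$,}\\ \mbox{then $\h'=\h$.}\end{array}\leqno(2.3)$$
Indeed, the $\h$-module $\q$ is irreducible unless $\g$ has two $\sigma$-invariant simple ideals. In that case it is the sum of two inequivalent irreducible modules, one in each ideal. So a subalgebra strictly larger than $\h$ contains a simple ideal of $\g$.

\head{2.3. The directions of the roots.}
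Let $\fa\subset\p$ be an abelian subspace with ${\rm dim}\,\fa\geq2$. Let $\z$ be its centralizer in $\g$, let $\fc$ be the center of $\z$, and set $\m:=\z^{\perp}$. Choose a maximal abelian subalgebra $\mathfrak t$ of $\z$. We regard the roots of $\g$ as real linear forms on $\mathfrak t$, with root vectors $e_{\alpha}\in\g^{\mathbb C}$ satisfying $[t,e_{\alpha}]=i\alpha(t)e_{\alpha}$. Let $\triangle'$ be the set of roots which do not vanish on $\fa$. The other roots vanish on $\fc$.

For an open ray $r\subset\fa^{\ast}$ from the origin, let $\n_r$ be the span of the $e_{\alpha}$ with $\alpha|_{\fa}\in r$. For a line $\ell=r\cup\{0\}\cup(-r)$, set
$$\m_{\ell}:=\g\cap(\n_r+\n_{-r}),\qquad W_{\ell}:=\sum_{\ell'\neq\ell}\m_{\ell'},\qquad\z_{\ell}:=[\m_{\ell},\m_{\ell}]_{\z}.$$
Then $\z+\m_{\ell}$ is a subalgebra with orthogonal complement $W_{\ell}$, and $\z_{\ell}+\m_{\ell}$ is the subalgebra generated by $\m_{\ell}$. We have
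$$[\m_{\ell},\m_{\ell'}]\subset W_{\ell}\cap W_{\ell'}\qquad(\ell\neq\ell').\leqno(2.4)$$
Choose one ray $r$ in each line, and let $J$ be the complex structure of $\m$ which is $\pm i$ on $\n_{\pm r}$. It commutes with $\ad\,\z$. Finally, $\m_{\ell}=\kk_{\ell}+\p_{\ell}$, where $\kk_{\ell}:=\kk\cap\m_{\ell}$ and $\p_{\ell}:=\p\cap\m_{\ell}$. For $a\in\fa$, the map $\ad\,a$ vanishes on $\m_{\ell}$ if $\ell$ annihilates $a$, and otherwise it interchanges $\kk_{\ell}$ and $\p_{\ell}$ isomorphically.

\section{Proof of Theorem A}
We begin with two algebraic statements in the setting of 2.3. Call two roots in $\triangle'$ {\it adjacent} if they are not orthogonal and their restrictions to $\fa$ are linearly independent.

\head{Lemma 3.1.} {\sl {\rm(i)} For every line $\ell$, the algebra $\z+\m_{\ell}$ acts faithfully on $W_{\ell}$. Moreover $\g=W_{\ell}+[W_{\ell},W_{\ell}]$ and $\z=\sum_{\ell'\neq\ell}\z_{\ell'}$.

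{\rm(ii)} Any two roots in $\triangle'$ which belong to the same simple ideal of $\g$ are joined by a chain of adjacent roots.}

\pf{Proof.} The kernel of the action is an ideal of $\g$ contained in $\z+\m_{\ell}$. The roots of each simple ideal span $\fa^{\ast}$, and ${\rm dim}\,\fa\geq2$. So the kernel is zero. An element orthogonal to $W_{\ell}+[W_{\ell},W_{\ell}]$ lies in this kernel. This gives the first equality, and the second follows from (2.4).

Consider the equivalence relation on $\triangle'$ generated by adjacency. Let $\alpha,\alpha'\in\triangle'$ be non-orthogonal roots whose restrictions lie on one line $\ell$. They belong to the same simple ideal of $\z+\m_{\ell}$. By (i), the trace form of $W_{\ell}$ on this ideal is a non-zero multiple of the inner product. Hence $\sum_{\beta}\ip{\beta}{\alpha}\ip{\beta}{\alpha'}\neq0$, where $\beta$ runs over the roots of $W_{\ell}$, and some $\beta$ is adjacent to both $\alpha$ and $\alpha'$.

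It follows that inequivalent roots $\alpha,\alpha'$ are orthogonal. Their sum is not a root. Otherwise both $\alpha\pm\alpha'$ would be roots, and one of them would lie in $\triangle'$ and be equivalent to both $\alpha$ and $\alpha'$. So the root vectors of different classes generate commuting subalgebras. Together these generate $\g^{\mathbb C}$ by (i), so each is an ideal. Hence each simple ideal contains only one class.\qed

\head{Proposition 3.2.} {\sl Let $\Lambda=\sum_{\ell}\Lambda_{\ell}$, where the subspaces $\Lambda_{\ell}\subset\m_{\ell}$ satisfy
$$\Lambda_{\ell}+J\Lambda_{\ell}=\m_{\ell},\qquad[\Lambda_{\ell},\Lambda_{\ell'}]\subset\Lambda\quad(\ell\neq\ell').$$

{\rm(i)} If $\Lambda\cap J\Lambda=0$, then there is a unique automorphism $\sigma$ of $\g$ which is ${\rm id}$ on $\Lambda$ and $-{\rm id}$ on $J\Lambda$. It is a Hermann involution with $\sigma|_{\fa}=-{\rm id}$ and $\Fix\sigma=\Lambda+[\Lambda,\Lambda]_{\z}$.

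{\rm(ii)} If $\Lambda\cap J\Lambda\neq0$, then $\Lambda\cap J\Lambda$ contains $\m\cap\g_1$ for some simple ideal $\g_1$ of $\g$.}

\pf{Proof.} Let $X_r$ denote the $\n_r$-component of $X\in\m$, and set $\Lambda_r:=\{X_r\,|\,X\in\Lambda\}$. This is a real subspace which spans $\n_r$ over ${\mathbb C}$. Let $r\subset\ell$ and $r'\subset\ell'$ be rays in different lines. The four open sectors bounded by $\pm r$ and $\pm r'$ are disjoint. So, for $X\in\m_{\ell}$ and $Y\in\m_{\ell'}$, the bracket $[X_r,Y_{r'}]$ is the sum of the components $[X,Y]_s$ over the rays $s$ between $r$ and $r'$. Therefore
$$[\Lambda_r,\Lambda_{r'}]\subset\sum_s\Lambda_s\qquad(r'\neq\pm r).\leqno(3.1)$$

Assume that $\Lambda\cap J\Lambda=0$. Then $\sum_r\Lambda_r$ is a real form of $\m^{\mathbb C}$. Its conjugation restricts to the involution $\sigma$ of $\m$ which is ${\rm id}$ on $\Lambda$ and $-{\rm id}$ on $J\Lambda$. By (3.1),
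$$\sigma[X,Y]=[\sigma X,\sigma Y]\qquad(X\in\m_{\ell},\ Y\in W_{\ell}).$$
By Lemma 3.1(i) we may regard $\z_{\ell}+\m_{\ell}$ as an algebra of endomorphisms of $W_{\ell}$. Conjugation by $\sigma|_{W_{\ell}}$ then defines an automorphism $\sigma_{\ell}$ of it which extends $\sigma|_{\m_{\ell}}$. It preserves the trace form of $W_{\ell}$. So it preserves $\z_{\ell}$, which is the orthogonal complement of $\m_{\ell}$ for this form. Thus
$$\sigma\circ\ad\,z\circ\sigma=\ad(\sigma_{\ell}z)\quad\mbox{on }\m=\m_{\ell}+W_{\ell}\qquad(z\in\z_{\ell}).$$
The algebra $\z$ is the sum of the $\z_{\ell}$ and acts faithfully on $\m$. Hence conjugation by $\sigma$ defines an automorphism of $\z$ which agrees with each $\sigma_{\ell}$ on $\z_{\ell}$. This extends $\sigma$ to $\g=\z+\m$, and the relations above show that the extension preserves all brackets. It is unique and involutive because $\m$ generates $\g$.

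Now $\sigma$ preserves $\fc$ and maps $\n_r$ to $\n_{-r}$. Considering the weight of $\sigma e_{\alpha}$ for $\alpha\in\triangle'$, we find a constant $c_{\alpha}>0$ with $\alpha(\sigma a)=-c_{\alpha}\alpha(a)$ for all $a\in\fa$. If $\alpha$ and $\beta$ are adjacent, one of $\alpha\pm\beta$ is a root, and linear independence on $\fa$ gives $c_{\alpha}=c_{\beta}$. By Lemma 3.1(ii), $c_{\alpha}$ takes a single value $c_j$ on each simple ideal $\g_j$. So $\sigma a=-\sum_jc_ja_{\g_j}$. The components $a_{\g_j}$ have equal lengths, and $\sigma$ is an isometry which permutes the simple ideals. Hence $c_j=1$, and $\sigma$ is a Hermann involution with $\sigma|_{\fa}=-{\rm id}$.

Finally, let $z\in\z\cap\Fix\sigma$ be orthogonal to $[\Lambda,\Lambda]$. Then $[z,\Lambda]$ is contained in $\Lambda$ and orthogonal to $\Lambda$. So $z$ centralizes $\Lambda+J\Lambda=\m$, and $z=0$. This proves (i).

For (ii), set $C_r:=\Lambda_r\cap i\Lambda_r$ and $C:=\sum_rC_r$. Then $C$ is the complexification of $\Lambda\cap J\Lambda$. By (3.1), $[C_r,\n_{r'}]\subset C$ for $r'\neq\pm r$. Hence $C\cap W_{\ell}^{\mathbb C}$ is invariant under $\m_{\ell}$, and so under $\z_{\ell}$. Thus $C_r$ is invariant under $\z_{\ell}$ for all $\ell\not\supset r$. By Lemma 3.1(i) it is invariant under $\z$, so it is spanned by root vectors.

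Let $e_{\alpha}\in C$ and let $\beta$ be adjacent to $\alpha$. Choose $\varepsilon=\pm1$ such that $\alpha+\varepsilon\beta$ is a root. Bracketing first with $e_{\varepsilon\beta}$ and then with $e_{-\alpha}$, we get $e_{\varepsilon\beta}\in C$. Since $C$ is invariant under complex conjugation, $e_{\beta}\in C$. Now (ii) follows from Lemma 3.1(ii).\qed

\bigskip
We do not assume analyticity, so we need the following lemma to pass from a dense subset to the whole submanifold.

\head{Lemma 3.3.} {\sl Let $M$ be a submanifold of positive codimension. Assume that each point of a dense subset has a neighborhood which is locally invariant under some Hermann action. Then $M$ is locally invariant under a unique Hermann action.}

\pf{Proof.} For $x\in M$, let $\h_x$ be the Lie algebra of the Killing fields whose normal component along $M$ vanishes to infinite order at $x$. Suppose that $x_i\to x$ and that Hermann involutions $\sigma_i$ with $\Fix\sigma_i\subset\h_{x_i}$ converge to $\sigma$. Then $\Fix\sigma\subset\h_x$, and equality holds by (2.3). By compactness, it follows that every $\h_x$ is the fixed algebra of a Hermann involution, and then that $x\mapsto\h_x$ is continuous.

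For a given $x$, the space $\h_x$ is the kernel of the linear map sending a Killing field to the $j$-jet at $x$ of its normal component, for some finite $j$. The dimension of this kernel is upper semicontinuous, so the same $j$ works near $x$. Hence $x\mapsto\h_x$ is smooth. By (2.3) it is locally constant on an open dense set, so it is constant. Uniqueness also follows from (2.3).\qed

\pf{Proof of Theorem A.} In Steps 1 to 4 we work near a point of an open dense subset of $M$. We shrink this subset several times so that certain ranks are locally constant.

\step{Step 1. The subspace $\Lambda$.}
We may assume that the dimension of the centralizer of $\nu_xM$ in $\g$ is constant. Then there is a smooth local map $g:M\to G$ with $g(x)o=x$ such that the centralizer $\z$ of
$$\fa_x:=\Ad(g(x))^{-1}\nu_xM\subset\p$$
does not depend on $x$. Indeed, take a normal field $\xi$ whose value $a$ at the given point $o$ has the same centralizer $\z$ as the normal space. The map $K\times(\p\cap\z)\to\p$ is a submersion at $(e,a)$. So we can choose $g$ such that $\Ad(g)^{-1}\xi$ lies in $\p\cap\z$ and is close to $a$. Its centralizer, and hence that of $\fa_x$, is then contained in $\z$, and equality holds by dimension.

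We use the notation of 2.3 for $\fa_x$. After shrinking, the partition of $\triangle'$ by lines and rays does not depend on $x$. So the subspaces $\m_{\ell}$ and the operator $J$ are constant, although the lines themselves may move. Set
$$\fb:=\p\cap\fc,\qquad\p':=\p\cap[\z,\z],\qquad{\cal D}:=\p'+\sum_{\ell}\p_{\ell}.$$
Then $\p=\fb\oplus{\cal D}$ and $\fa_x\subset\fb$. Let $\omega:=g^{-1}dg$, $\psi:=\omega_{\m}$ and $\varphi:=\omega_{\kk\cap\m}$. We identify $T_xM$ with $\p\ominus\fa_x$ through $\omega_{\p}$, so that ${\cal D}$ is a distribution on $M$.

A normal field is now a function $a$ with $a(x)\in\fa_x$, and its covariant derivative is $da(X)+[\omega_{\kk}(X),a]$. Since $da$ takes values in $\fb$, we get
$$A_aX\in[a,\varphi X]+\fb.\leqno(3.2)$$
By the symmetry of $A_a$, the form $\ip{[a,\varphi X]}{Y}$ is symmetric in $X,Y\in{\cal D}$. Taking $X\in\p'$, we get $\varphi(\p')=0$. Next take $X\in\p_{\ell}$ and $Y\in\p_{\ell'}$ with $\ell\neq\ell'$. As a function of $a$, the form lies both in $\ell$ and in $\ell'$, so it vanishes. Hence $\varphi(\p_{\ell})\subset\kk_{\ell}$. Therefore
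$$\Lambda:=\psi({\cal D})=\sum_{\ell}\Lambda_{\ell},\qquad\Lambda_{\ell}:=\{X+\varphi X\,|\,X\in\p_{\ell}\}\subset\m_{\ell}.$$
The same symmetry gives $[a,\Lambda_{\ell}]\perp\Lambda_{\ell}$. If $\ell$ does not annihilate $a$, the quadratic form $\ip{[a,Z]}{JZ}$ is definite on $\m_{\ell}$. So $\Lambda_{\ell}\cap J\Lambda_{\ell}=0$, and $\m_{\ell}=\Lambda_{\ell}\oplus J\Lambda_{\ell}$ by dimension.

\step{Step 2. The involution.}
Consider the connection $D:=d+\ad\,\omega_{\z}$ on $M\times\g$. It preserves the bracket, each $\m_{\ell}$, and $J$. The $\m$-component and the $\fb$-component of the Maurer-Cartan equation are
$$\psi(L_XY)=D_X(\psi Y)-D_Y(\psi X)+[\psi X,\psi Y]_{\m},\leqno(3.3)$$
$$\omega_{\fb}(L_XY)=[\psi X,\psi Y]_{\fb}\qquad(X,Y\mbox{ sections of }{\cal D}).\leqno(3.4)$$
Let $X$ be a section of $\p'+\p_{\ell}$ and $Y$ be a section of $\p_{\ell'}$, where $\ell\neq\ell'$. By (2.4) and (3.4), $L_XY$ lies in ${\cal D}$. So the left side of (3.3) lies in $\Lambda$. The three terms on the right lie in $\m_{\ell'}$, $\m_{\ell}$ and $W_{\ell}\cap W_{\ell'}$, respectively. Hence each of them lies in $\Lambda$.

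The third term gives $[\Lambda_{\ell},\Lambda_{\ell'}]\subset\Lambda$. So Proposition 3.2(i) provides a Hermann involution $\sigma=\sigma(x)$, which is smooth in $x$ because $\m$ generates $\g$. The first term shows that $\Lambda\cap W_{\ell}$ is $D$-parallel in the direction $X$. Hence the derivation $\sigma\circ D_X\sigma$ of $\g$ vanishes on $W_{\ell}$, and $D_X\sigma=0$ by Lemma 3.1(i). Moreover $\ad(\psi X)$ commutes with $\sigma$, since $\psi X\in\Lambda$. Set
$$\widetilde{\sigma}:=\Ad(g)\circ\sigma\circ\Ad(g)^{-1}.$$
Its derivative along $X$ is conjugate to $D_X\sigma+[\ad(\psi X),\sigma]$. We conclude that
$$d\widetilde{\sigma}({\cal D})=0.\leqno(3.5)$$

\step{Step 3. Proof of {\rm(i)}.}
We may assume that the map $\widetilde{\sigma}$ has constant rank and that, for $\h=\Fix\sigma(x)$, the dimension of $\h_{\p}$ is constant. Let $S$ be a level set of $\widetilde{\sigma}$ and $H$ be the corresponding symmetric subgroup. By (3.5) and (3.4), $T_xS$ contains ${\cal D}$ and $[\Lambda,\Lambda]_{\fb}$. The latter space is $\h_{\fb}$ by Proposition 3.2(i). So $\h_{\p}\subset T_xS$, that is, $S$ is locally invariant under $H$. Thus $M$ is locally foliated by open parts of Hermann orbits.

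These orbits are principal. Indeed, $\Lambda$ projects isomorphically onto $\p\cap\m$, so $\h\cap\kk$ and $\q\cap\p$ lie in $\z$. Since $\sigma$ and $\theta$ preserve $\fc$ and $[\z,\z]$, the normal space of the orbit is
$$\q\cap\p=(\q\cap\fb)\oplus(\q\cap\p').$$
The isotropy algebra $\h\cap\kk$ centralizes $\fb$. It also acts trivially on $\q\cap\p'\subset T_xS$, because the orbits in $S$ have constant dimension. So its slice representation is trivial, and the orbit has maximal dimension.

\step{Step 4. Proof of {\rm(ii)}.}
Assume that $R^{\perp}=0$. By (2.2) the shape operators commute. We shall show that $\widehat{\Lambda}:=\psi(T_xM)$ equals $\Lambda$.

Let $\varphi_{\ell}:T_xM\to\kk_{\ell}$ be the components of $\varphi$, and let $\varphi_{\ell}^{\ast}$ be their adjoints. By (3.2), $A_aY=-\varphi_{\ell}^{\ast}[a,Y]$ for $Y\in\p_{\ell}$. Let $\ell'\neq\ell$ and $Y'\in\p_{\ell'}$. Choose $a$ not annihilated by $\ell$, and $a'$ annihilated by $\ell$ but not by $\ell'$. Then
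$$\ip{A_aY}{A_{a'}Y'}=\ip{A_{a'}Y}{A_aY'}=0.$$
So the images of the maps $\varphi_{\ell}^{\ast}$ are mutually orthogonal. By Step 1, the image of $\varphi_{\ell}^{\ast}$ lies in $\p_{\ell}+(\fb\ominus\fa_x)$. Hence the projections $\fb_{\ell}$ of these images to $\fb\ominus\fa_x$ are mutually orthogonal too. In $\fb\ominus\fa_x$, the map $\varphi_{\ell}$ vanishes on the orthogonal complement of $\fb_{\ell}$. It follows that
$$\widehat{\Lambda}=\sum_{\ell}\widehat{\Lambda}_{\ell},\qquad\widehat{\Lambda}_{\ell}:=\Lambda_{\ell}+\varphi_{\ell}(\fb_{\ell})\subset\m_{\ell}.$$
We may assume that these spaces have constant dimensions. Apply (3.3) to vector fields with $\psi X\in\widehat{\Lambda}_{\ell}$ and $\psi Y\in\widehat{\Lambda}_{\ell'}$. As in Step 2, we get $[\widehat{\Lambda}_{\ell},\widehat{\Lambda}_{\ell'}]\subset\widehat{\Lambda}$ for $\ell\neq\ell'$. On the other hand,
$${\rm dim}(\widehat{\Lambda}\cap J\widehat{\Lambda})=2({\rm dim}\,\widehat{\Lambda}-{\rm dim}\,\Lambda)\leq2\,{\rm dim}(\fb\ominus\fa_x)<2\,{\rm dim}\,\fb.$$
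For each simple ideal $\g_1$, its roots in $\triangle'$ span $\fb^{\ast}$, so ${\rm dim}(\m\cap\g_1)\geq2\,{\rm dim}\,\fb$. By Proposition 3.2(ii), $\widehat{\Lambda}\cap J\widehat{\Lambda}=0$. Hence $\widehat{\Lambda}=\Lambda$.

Thus $TM={\cal D}+{\rm Ker}\,\psi$. For a section $X$ of ${\rm Ker}\,\psi$, (3.3) shows that $\Lambda$ is $D$-parallel in the direction $X$, so $d\widetilde{\sigma}(X)=0$ as in Step 2. Together with (3.5), this shows that $\widetilde{\sigma}$ is locally constant on an open dense subset of $M$. Lemma 3.3 gives the Hermann action. The density of the principal points follows from Step 3, and the last assertion follows from 2.2 with $M_0:=M\cap\Sigma$.

\step{Step 5. Proof of {\rm(iii)}.}
It suffices to show that $M$ is locally invariant under a Hermann action whose orbits are principal and open in $M$ on an open dense subset. Then every smooth $H$-invariant function on $N$ is constant on $M$, so $M$ lies in one orbit.

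If ${\rm codim}\,M={\rm rank}\,N$, then $\fa_x=\fb$ and $TM={\cal D}$. So (3.5) and Lemma 3.3 give the action. Its principal orbits have codimension at most ${\rm rank}\,N$, and the claim follows from Step 3.

Now assume (E2) and (E3) locally. By (ii), we must show that $M_0$ is a point. Let $o\in M_0$ lie on a principal orbit, and identify $\Sigma$ locally with $\fa':=\q\cap\p$. Let $\beta$ be a root of $\g$ with respect to $\fa'$ which does not vanish on $\nu_oM$. On the real root space of $\pm\beta$ we have $\Ad(\exp a)=e^{\beta(a)I}$ for $a\in\fa'$, where $I$ is a complex structure which anticommutes with $\sigma$ and $\theta$. So $\sigma\theta$ is unitary there. Let $e^{2it_0}$ be one of its eigenvalues.

If $\beta(a)\in t_0+\pi{\mathbb Z}$ and $y=(\exp a)o$, then $\sigma\theta_y=e^{-2\beta(a)I}\sigma\theta$ has a non-zero fixed space in the root space. This space is invariant under $I$ and $\sigma$, so it contains some $Z\neq0$ in $\h\cap\kk_y$. The Killing field $Z$ is tangent to $M$ and vanishes at $y$. It does not vanish on $M_0$, because it does not centralize $\fa'$.

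Let $\xi_v$ ($v\in\nu_oM$) be the parallel normal fields of $M$ near $o$. We have shown that, for $x\in M_0$ and $j\in{\mathbb Z}$, the vector $\xi_v(x)$ is focal for all $v$ in the hyperplane
$$\{v\,|\,\beta(x+\xi_v(x))=t_0+j\pi\}.$$
By (E3), the set of all $v$ for which $\xi_v(x)$ is focal does not depend on $x$. It has empty interior, so these hyperplanes cannot move with $x$. Using $j=0$ and $j=1$, we see that the affine function $v\mapsto\beta(x+\xi_v(x))$ does not depend on $x$. So $\beta$ is constant on $M_0$. An element of $\fa'$ annihilated by all such $\beta$ centralizes the space $\m$ of $\fa=\nu_oM$, so it is zero by Lemma 3.1(i). Hence $M_0$ is a point.\qed

\section{Proofs of Theorems B and C}
We shall use the following result of Wilking ([Wil], Corollary 10). His theory of dual foliations is also the basis of [L].

\head{Fact 3 ([Wil]).} {\sl Let $c:{\mathbb R}\to N$ be a geodesic in a manifold of non-negative sectional curvature. Let ${\cal V}$ be a $({\rm dim}\,N-1)$-dimensional space of normal Jacobi fields along $c$ with $\ip{Y_1'}{Y_2}=\ip{Y_1}{Y_2'}$ for all $Y_1,Y_2\in{\cal V}$. Then ${\cal V}$ is spanned by its parallel fields and its fields which vanish somewhere.}

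\pf{Proof of Theorem B.} Suppose that the sections are not flat. Locally, ${\cal F}$ is given by a Riemannian submersion which maps the sections isometrically to a locally symmetric space of non-negative curvature. Compose it with the projection to a non-flat irreducible local factor. The new submersion again has an integrable horizontal distribution and fibers of positive dimension. So we may assume that the sections are irreducible and of compact type.

Let $M$ be the fiber through $o$. Set $\s:=\nu_oM\neq\p$ and $\g_{\s}:=\s+[\s,\s]$. The algebra $\g_{\s}$ is semisimple and is isomorphic to the algebra of Killing fields of the section. Let $G_{\s}$ be the corresponding connected subgroup. In this proof, $\z$ denotes the centralizer of $\g_{\s}$ and $\m:=(\g_{\s}+\z)^{\perp}$. The decomposition $\g=\g_{\s}\oplus\z\oplus\m$ is orthogonal and is invariant under $\theta$ and $G_{\s}$.

\step{Step 1. An isotropic subspace.}
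Each $v\in\s$ extends to a basic normal field $\xi_v$ of $M$, which is parallel because the horizontal distribution is integrable. The isometry $v\mapsto\xi_v(x)$ preserves the curvature tensors of the sections, so it extends to a homomorphism $\g_{\s}\to\g$ depending smoothly on $x$. The derivative of this family along $X\in T_oM$ is a cocycle, and hence a coboundary by Whitehead's lemma. Taking $\p$-components in (2.1), we obtain a linear map $\varphi:T_oM\to\kk\cap\z^{\perp}$ with
$$A_vX=[v,\varphi X]\qquad(v\in\s).$$
Since $A_vX\perp\s$, we have $\varphi X\in\m$. Set $\Lambda:=\{X+\varphi X\,|\,X\in\p\cap\m\}$. The symmetry of $A_v$ means that $[\Lambda,\Lambda]\perp\s$. The equation (2.2) with $R^{\perp}=0$ becomes
$$\ip{[v,v']}{[\varphi X,\varphi Y]+[X,Y]}=0\qquad(v,v'\in\s),$$
which means that $[\Lambda,\Lambda]\perp[\s,\s]$. Therefore
$$[\g_{\s},\Lambda]\perp\Lambda.\leqno(4.1)$$

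\step{Step 2. No non-zero $v\in\s$ commutes with a non-zero vector of $\p\cap\m$.}
Let $d$ be the dimension of $\p\cap\m\cap{\rm Ker}\,\ad\,v$. The rank of $\ad\,v$ on $\m$ is $2({\rm dim}\,\Lambda-d)$, and the same holds for every $u\in\Ad(G_{\s})v$. By (4.1), $\Lambda$ is isotropic for the form $\ip{[u,\cdot]}{\cdot}$. Hence ${\rm dim}(\Lambda\cap{\rm Ker}\,\ad\,u)\geq d$.

Choose $u$ for which this dimension is minimal, so that the spaces $\Lambda\cap{\rm Ker}\,\ad\,u$ form a vector bundle near $u$. Let $Z\in\Lambda\cap{\rm Ker}\,\ad\,u$ and $y\in[u,\g_{\s}]$. Take a curve $Z(t)\in\Lambda$ with $Z(0)=Z$ which commutes with $\Ad(\exp ty)u$. Differentiating at $t=0$, we get $[u,\dot Z-[y,Z]]=0$. Since $[y,Z]$ lies in the image of $\ad\,u$, it follows from (4.1) that
$$\|[y,Z]\|^2=\ip{\dot Z}{[y,Z]}=0.$$
The subalgebra generated by $[u,\g_{\s}]$ is an ideal of $\g_{\s}$. It is all of $\g_{\s}$, because $u$ has a non-zero component in each simple ideal. So $Z\in\z\cap\m=0$, and $d=0$.

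\step{Step 3. A submodule on which all transvections are injective.}
Suppose that $\s$ contains an abelian plane. Then $\p\cap\m$ is a sum of weight spaces for this plane, each of which commutes with a non-zero vector of the plane. By Step 2, $\p\cap\m=0$. Then $[\s,\m]=0$, so $\m=0$ and $\g_{\s}$ is a proper non-zero $\theta$-invariant ideal. This contradicts the irreducibility of $N$. Hence the complete totally geodesic submanifold $\Sigma:=G_{\s}\cdot o$ has rank one.

Fix $v\neq0$ in $\s$. Since ${\rm rank}\,N\geq2$, some vector of $\p\setminus{\mathbb R}v$ commutes with $v$. Its $\s$-component is a multiple of $v$ and its $\m$-component vanishes by Step 2. So there is $w\neq0$ in $\p\cap\z$. Set $V:=[w,\m]\subset\m$. This space is invariant under $G_{\s}$ and $\theta$, and $\ad\,w$ interchanges $\kk\cap V$ and $\p\cap V$ isomorphically. The elements of $\z$ which centralize $\m$ form a proper $\theta$-invariant ideal of $\g$, which must be zero. Hence $V\neq0$, and so $\p\cap V\neq0$.

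The kernel of $\ad\,v$ in $V$ is invariant under $\theta$ and $\ad\,w$, and it meets $\p$ trivially by Step 2. So it is zero. Every tangent vector of $\Sigma$ is conjugate under $G_{\s}$ to a multiple of $v$. We conclude that
$$Z\perp V\quad\mbox{if $Z\in\m$ commutes with some $u\neq0$ in $T_p\Sigma$ ($p\in\Sigma$).}\leqno(4.2)$$

\step{Step 4. The contradiction.}
For $p\in\Sigma$, the space $\Lambda\cap\kk_p$ consists of the fields in $\Lambda$ which vanish at $p$. It is zero for $p=o$. So the set $F$ where it is non-zero is a proper real analytic subset of $\Sigma$. Stratify $F$ by submanifolds on which ${\rm dim}(\Lambda\cap\kk_p)$ is constant. Almost every geodesic $c$ of $\Sigma$ is not contained in $F$ and misses all strata of codimension at least two. Fix such a geodesic.

Suppose that $Z\in\Lambda\setminus\{0\}$ vanishes at a point $p$ of $c$. The stratum of $p$ is a hypersurface of $\Sigma$. Since ${\rm dim}\,\Sigma\geq2$, it contains a curve $p(t)$ through $p$ with initial velocity $u\neq0$. Choose a curve $Z(t)\in\Lambda\cap\kk_{p(t)}$ with $Z(0)=Z$. Differentiating the equation $Z(t)_{\p_{p(t)}}=0$, we get $\dot Z_{\p_p}=[u,Z]$. By (4.1),
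$$\|[u,Z]\|^2=\ip{\dot Z}{[u,Z]}=0.$$
So $Z\perp V$ by (4.2). If $Z\in\Lambda$ is parallel along $c$, then $Z$ commutes with $\dot c(0)$, and again $Z\perp V$.

Restriction to $c$ embeds $\Lambda$ in the space of Jacobi fields with values in the bundle $\m\cap\p_{c(t)}$. This bundle is parallel, invariant under the Jacobi operator and of rank ${\rm dim}\,\Lambda$. By (4.1), these fields satisfy the symmetry condition of Fact 3. Add to them the normal Jacobi fields which are orthogonal to this bundle and vanish at $t=0$, and apply Fact 3. It follows that $\Lambda$ is spanned by fields which are parallel along $c$ or vanish at a point of $c$. Hence $\Lambda\perp V$. But $\Lambda$ projects onto $\p\cap\m$, which contains $\p\cap V\neq0$. This contradiction proves (i).

By (i), each leaf $M$ has flat sections and flat normal connection. Let $\h$ be the algebra given by Theorem A(ii). Along a flat section, the tangent space is a constant subspace of $\g$. So $\h$ is orthogonal to the normal spaces of the nearby leaves, that is, it is tangent to them. By (2.3), $\h$ is locally constant on the domain of ${\cal F}$. This proves (ii).\qed

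\bigskip
The first half of the next proof follows the proof of the normal holonomy theorem of Olmos [O1] and the construction of partial tubes in [B].

\pf{Proof of Theorem C.} We may pass to the universal covering of $M$. Define an algebraic curvature tensor on $\nu_yM$ by
$$\ip{{\cal R}_y(\xi\wedge\eta)}{\xi'\wedge\eta'}:=\ip{[\xi,\eta]}{[\xi',\eta']}-{\rm Tr}([A_{\xi},A_{\eta}][A_{\xi'},A_{\eta'}]).$$
It is positive semi-definite on $\wedge^2\nu_yM$. By (2.2), its kernel is the orthogonal complement of the endomorphisms (1.1). So its image is their span. Let $\ff$ be the Lie algebra of $\Phi:=\Phi_x$. Consider all parallel translates to $x$ of the tensors ${\cal R}_y$ and their conjugates under $\Phi$. Their images span an ideal of $\ff$ containing the generators, and hence they span $\ff$. Take a finite sum of them with image $\ff$ and average it over the closure of $\Phi$. The result is a $\Phi$-invariant positive semi-definite algebraic curvature tensor with image $\ff$.

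By Cartan's construction, $\Phi$ is compact and acts as the sum of a trivial representation and the isotropy representation of a symmetric space of compact type. So there is a subspace $\fa\subset\nu_xM$ with $\Phi\cdot\fa=\nu_xM$ and $\ip{\ff\fa}{\fa}=0$. For a regular $v\in\fa$, the space $\fa$ is the normal space of $\Phi\cdot v$ and is fixed by the isotropy group of $v$. If $\Phi$ is not transitive on the unit sphere, then ${\rm dim}\,\fa\geq2$.

Let $P$ be the principal $\Phi$-bundle of the maps $b=\tau\circ\phi:\nu_xM\to\nu_yM$, where $\phi\in\Phi$ and $\tau$ is a parallel translation. Since $\wedge^2\fa\perp\ff$, each $b(\fa)$ is abelian. Fix a small connected open set $U\subset M$ and a sufficiently short regular $v\in\fa$. Then
$$M':=\{\exp(bv)\,|\,b\in P|_U\}$$
is a connected submanifold of codimension ${\rm dim}\,\fa$. For $a\in\fa$, the element $ba\in\g$ commutes with $bv$. So it belongs to $\p_{\exp(tbv)}$ for all $t$, and it is a parallel field along this geodesic.

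Let $b(s)$ be a curve in $P$. By (2.1),
$$\ip{\tfrac{d}{ds}(ba)}{ba'}\in\ip{\ff a}{a'}=\{0\}\qquad(a,a'\in\fa).\leqno(4.3)$$
Let $Y$ be the Jacobi field of the variation $\exp(t\,b(s)v)$. The function $\ip{Y(t)}{ba}$ is affine in $t$. It vanishes at $t=0$, and so does its derivative, by (4.3). Hence $b(\fa)$ is the normal space of $M'$ at $\exp(bv)$. By (2.1) and (4.3), the normal fields $ba$ of $M'$ are parallel.

By Theorem A(ii), $M'$ is locally invariant under a Hermann action, whose cohomogeneity is at least ${\rm dim}\,\fa$. Its algebra $\h$ is orthogonal to all the spaces $b(\fa)$, and these cover the normal spaces of $U$. So $U$ is locally invariant under this action, and by Lemma 3.3 so is $M$. If $M$ is an orbit of a connected subgroup of $G$, then the Lie algebra of that subgroup lies in $\h$ by (2.3). So $M$ is a complete open part of an $H$-orbit, that is, it is the whole orbit.\qed

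\section{The mean curvature flows of submanifolds with flat sections}
For a Hermann action with section $\Sigma$, let ${\bf X}$ be the vector field on the regular part of $\Sigma$ whose value at $x$ is the mean curvature vector of $H\cdot x$. This is the vector field whose integral curves describe the flows of the principal orbits in [Koi1]. By Theorem A, it governs the flow without the assumption (E3).

\head{Proposition 5.1.} {\sl Let $f_0:M\to N$ be a compact submanifold of codimension at least two with flat sections and flat normal connection. Let $H$ and $M_0\subset\Sigma$ be as in Theorem A{\rm(ii)}, and let $f_t$ be the mean curvature flow starting at $f_0$. Then the following statements hold:

{\rm(i)} Every $f_t(M)$ is invariant under $H$ and has flat sections.

{\rm(ii)} The submanifolds $f_t(M_0)$ stay in $\Sigma$ and evolve by
$$\frac{\partial f_t}{\partial t}={\bf H}^{\Sigma}_t+{\bf X}^{\perp},$$
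where ${\bf H}^{\Sigma}_t$ is the mean curvature vector of $f_t(M_0)$ in the flat manifold $\Sigma$ and $\perp$ denotes the component normal to $f_t(M_0)$.

{\rm(iii)} If ${\rm codim}\,M={\rm rank}\,N$, then $f_t(M)=H\cdot x(t)$ for an integral curve $x(t)$ of ${\bf X}$.}

\pf{Proof.} The Killing fields in $\h$ induce complete vector fields on $M$. So the universal covering group of $H$ acts on $M$, and $f_0$ is equivariant. By the uniqueness of the flow, every $f_t$ is an equivariant immersion. In particular, the dimension of $H\cdot f_t(x)$ does not depend on $t$. So the points on principal orbits remain dense, and (i) follows from 2.2.

For $x\in M_0$, the curve $t\mapsto f_t(x)$ meets only principal orbits and is normal to them. So it stays in $\Sigma$. Take the trace of the second fundamental form of $f_t$ separately over the tangent spaces of $f_t(M_0)$ and of the orbit. Since $\Sigma$ is totally geodesic, the two traces are ${\bf H}^{\Sigma}_t$ and ${\bf X}^{\perp}$. This proves (ii). In the case (iii), $M_0$ is a point by Theorem A(iii).\qed

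\pf{Example.} Let $N=SU(6)/Sp(3)$, which has rank two. By Theorem A(iii), a submanifold of codimension two with flat sections is an open part of a principal orbit of a Hermann action of cohomogeneity two. Up to conjugacy, these are the actions of $Sp(3)$ and $SO(6)$ (see [Kol]), which are Examples 1 and 2 of [Koi1] for $n=3$. So Propositions 4.1 and 4.2 of that paper describe the flow of every compact submanifold of codimension two with flat sections in $N$. Unless the submanifold is minimal, it collapses to a singular orbit in finite time.

\vspace{1truecm}
\centerline{{\bf References}}
\vspace{0.4truecm}

{\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[B] M. Br\"uck, Equifocal families in symmetric spaces of compact type, J. Reine Angew. Math. {\bf 515} (1999) 73-95.

[Ch] U. Christ, Homogeneity of equifocal submanifolds, J. Differential Geom. {\bf 62} (2002) 1-15.

[HL] E. Heintze and X. Liu, Homogeneity of infinite dimensional isoparametric submanifolds, Ann. of Math. {\bf 149} (1999) 149-181.

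[HPTT] E. Heintze, R. S. Palais, C. L. Terng and G. Thorbergsson, Hyperpolar actions on symmetric spaces, in: Geometry, topology and physics for Raoul Bott, Internat. Press, Cambridge, MA, 1995, 214-245.

[He] S. Helgason, Differential geometry, Lie groups, and symmetric spaces, Academic Press, New York, 1978.

[Koi1] N. Koike, The mean curvature flow for equifocal submanifolds, arXiv preprint, 2009.

[Koi2] N. Koike, Collapse of the mean curvature flow for equifocal submanifolds, Asian J. Math. {\bf 15} (2011) 101-128.

[Koi3] N. Koike, The constancy of principal curvatures of curvature-adapted submanifolds in symmetric spaces, Differential Geom. Appl. {\bf 35} (2014) 103-113.

[Kol] A. Kollross, A classification of hyperpolar and cohomogeneity one actions, Trans. Amer. Math. Soc. {\bf 354} (2002) 571-612.

[KL] A. Kollross and A. Lytchak, Polar actions on symmetric spaces of higher rank, Bull. London Math. Soc. {\bf 45} (2013) 341-350.

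[LR] X. Liu and M. Radeschi, Polar foliations on symmetric spaces and mean curvature flow, J. Reine Angew. Math. {\bf 791} (2022) 135-155.

[L] A. Lytchak, Polar foliations of symmetric spaces, Geom. Funct. Anal. {\bf 24} (2014) 1298-1315.

[O1] C. Olmos, The normal holonomy group, Proc. Amer. Math. Soc. {\bf 110} (1990) 813-818.

[O2] C. Olmos, Homogeneous submanifolds of higher rank and parallel mean curvature, J. Differential Geom. {\bf 39} (1994) 605-627.

[TT] C. L. Terng and G. Thorbergsson, Submanifold geometry in symmetric spaces, J. Differential Geom. {\bf 42} (1995) 665-718.

[Wie] S. Wiesendorf, Hyperpolarity of polar foliations of codimension two, arXiv:2611.08480.

[Wil] B. Wilking, A duality theorem for Riemannian foliations in nonnegative sectional curvature, Geom. Funct. Anal. {\bf 17} (2007) 1297-1320.
}

\end{document}
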